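\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Sb}{\widehat{S}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\DF}{\operatorname{DF}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Env}{\operatorname{P}}
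\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{K-polystability of constant scalar curvature K\"ahler pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that a polarised normal pair carrying a constant scalar curvature K\"ahler metric is log canonical and K-polystable. The metric may be complete or incomplete, and its potential may have infinite energy. Examples show that the conclusion cannot be strengthened to uniform K-polystability, and that normality cannot be dropped.
\end{abstract}

\section{Introduction}
A constant scalar curvature K\"ahler (cscK) metric on a polarised manifold $(X,L)$ forces $(X,L)$ to be stable in an algebro-geometric sense. For K-stability \cite{don_toric} the weak inequality is due to Donaldson \cite{don_calabi} and the strict one to Stoppa. Test configurations are always taken to be normal, see \cite{lixu}.

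\begin{theorem}[Stoppa \cite{stoppa}]\label{stoppa}
A polarised manifold with a cscK metric and discrete automorphism group is K-stable.
\end{theorem}

On manifolds this circle of ideas is now well understood. Berman, Darvas and Lu \cite{bdl} proved K-polystability in the presence of automorphisms. They also proved coercivity of the K-energy, which gives a uniform form of stability \cite{bhj2,hisamoto}. Uniform forms of stability in turn imply existence \cite{cc,bj,dz,trusiani}.

On log terminal varieties, coercivity is known to produce singular cscK metrics \cite{ptt,pt,liu} and to be equivalent to uniform stability \cite{fhx}. In the direction of Theorem \ref{stoppa}, the closest results are those of Berman \cite{berman} for K\"ahler-Einstein log Fano pairs and of Aoi, Hashimoto and Zheng \cite{ahz} for cone singularities along a smooth divisor. For metrics of Poincar\'e type, Aoi \cite{aoi} obtained semistability under assumptions on holomorphic vector fields. By Odaka \cite{odaka} a normal K-semistable variety is log canonical, so this is the largest class of normal singularities for which such a theorem can hold. In this paper we treat all of it.

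A \emph{polarised pair} $(X,\Delta,L)$ consists of a normal projective variety $X$ of dimension $n$, an effective $\Q$-divisor $\Delta$ such that $K=K_X+\Delta$ is $\Q$-Cartier, and an ample line bundle $L$. Fix a Fubini-Study form $\om\in c_1(L)$, and a distance $d\le1$ induced by a projective embedding, with $d(\cdot,\emptyset)=1$. A smooth metric on $K$, with curvature $\theta$, defines a volume form $\mu$ on $X^{\rm reg}\setminus\operatorname{Supp}\Delta$ with $dd^c\log\mu=\theta$.

\begin{definition}\label{csck}
A \emph{cscK metric} on $(X,\Delta,L)$ is a positive current $\om_\ph=\om+dd^c\ph$ which is a smooth cscK metric on some nonempty Zariski open set $U\subset X^{\rm reg}\setminus\operatorname{Supp}\Delta$, and satisfies:
\begin{enumerate}
\item $\int_U\om_\ph^n=L^n$;
\item there is a Zariski closed set $Z$ of codimension at least $2$ such that for every $a>0$
\[\big|\log(\om_\ph^n/\mu)\big|\le -a\log d(\cdot,X\setminus U)-C_a\log d(\cdot,Z)+C_a .\]
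\end{enumerate}
\end{definition}

The first condition ties the metric to $L$. The second says that its cone angles, read off from the volume form, are those prescribed by $\Delta$. If $\Delta=0$ and $U=X^{\rm reg}$, it only asks that $\om_\ph^n/\om^n$ lie between two powers of the distance to the singular set. The definition covers cone metrics, metrics of Poincar\'e type, the K\"ahler-Einstein metrics of \cite{egz,bbegz,bg}, and all cscK metrics on log terminal varieties with $\ph$ and $\log(\om_\ph^n/\mu)$ bounded. Nothing is assumed about curvature, completeness or energy.

\begin{theorem}\label{main}
If a polarised pair $(X,\Delta,L)$ admits a cscK metric, then it is log canonical and K-polystable. In particular it is K-stable if its automorphism group is finite.
\end{theorem}

The smooth case suggests that the stability should be uniform, and moduli theory suggests allowing semi-log canonical singularities. Both extensions are false.

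\begin{theorem}\label{sharp}
\begin{enumerate}
\item There is a log canonical polarised fourfold, with $\Delta=0$, which has a cscK metric of finite energy and is not uniformly K-polystable.
\item There is a polarised normal crossing surface with finite automorphism group which is not K-stable, although its normalisation, with the conductor as boundary, has a cscK metric.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not know whether the polynomial bound along $Z$ in Definition \ref{csck} can be removed.
\end{remark}

The first example shows that Theorem \ref{main} cannot be proved through coercivity. Moreover the K-energy of our metric need not be defined. We use instead one implicit Euler step for the K\"ahler-Ricci flow (compare \cite{rubinstein}). Put $\om_\eps=\om+\eps\theta$ and $V_\eps=(L+\eps K)^n$, and let $T_\eps\ph$ solve
\begin{equation}\label{T}
(\om_\eps+dd^cT_\eps\ph)^n=V_\eps\,e^{(T_\eps\ph-\ph)/\eps}\mu .
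\end{equation}
Let $\Sb=-nK\cdot L^{n-1}/L^n$. We call a potential $\ph$ of full Monge-Amp\`ere mass a \emph{weak solution} if
\begin{equation}\label{W}
(\om_\eps+dd^cT_\eps\ph)^n\le(1-\eps\Sb/n)^n\,\om_\ph^n\qquad\text{for all small }\eps>0 .
\end{equation}
We show that a cscK metric is a weak solution. As in \cite{bdl}, we then follow the geodesic ray of a test configuration starting at this metric. If the Donaldson-Futaki invariant vanishes, the ray consists of weak solutions, and we can apply the following rigidity statement. The endpoints of a geodesic will always differ by a bounded function.

\begin{proposition}\label{rigid}
Let $\ph_t$ be a geodesic of weak solutions such that $\om_{\ph_0}$ is a cscK metric. Then there is a holomorphic vector field $\xi$ on $(X,\Delta,L)$ such that $\Im\xi$ preserves $\ph_0$ and $\ph_t=g_t^*\ph_0$, where $g_t$ is the flow of $\Re\xi$.
\end{proposition}

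The main ingredients are:
\begin{enumerate}
\item a convexity property of $T_\eps$ (Proposition \ref{convex}), obtained with the method of Berman and Berndtsson \cite{bb};
\item a variational characterisation of weak solutions (Proposition \ref{var}), using a variant of the $K^\beta$-energy of Darvas and Zhang \cite{dz,dz2};
\item a local regularity theorem for weak solutions which are uniformly close to a smooth one (Proposition \ref{reg}), in the spirit of Savin \cite{savin}.
\end{enumerate}
The last one replaces the global linear analysis of \cite{stoppa} and \cite{bdl}, which is not available here.

\section{General theory}
We write $V=L^n$ and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. The scalar curvature is the trace of the Ricci form.

\begin{definition}[K-polystability, see \cite{bhj1}]
A \emph{test configuration} is a normal variety $\cX$, flat and projective over $\C$, with a relatively ample $\Q$-line bundle $\cL$, a $\C^*$-action on $(\cX,\cL)$ covering the standard one, and an isomorphism $(\cX_1,\cL_1)\cong(X,L)$. Compactify it trivially at infinity and let $\bar\Delta$ be the closure of the orbit of $\Delta$. The \emph{Donaldson-Futaki invariant} is
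\[\DF(\cX,\cL)=\frac{(K_{\bar\cX/\PP^1}+\bar\Delta)\cdot\bar\cL^n}{V}+\Sb\,\frac{\bar\cL^{n+1}}{(n+1)V}.\]
The pair is \emph{K-polystable} if $\DF\ge0$ always, with equality only for products, that is, test configurations induced by a $\C^*$-action on some $(X,\Delta,L^m)$.
\end{definition}

Let $\pi:Y\to X$ be a log resolution and $\om_Y$ a K\"ahler form on $Y$. Write $\pi^*K=K_Y+\sum b_iD_i$. Then $\mu=\prod|s_i|^{-2b_i}d\lambda$ for a smooth volume form $d\lambda$. The pair is log canonical if all $b_i\le1$, and $b_i<0$ only if $D_i$ is exceptional. All $L^p$ norms refer to $d\lambda$.

Products of currents are non-pluripolar products on $Y$. We denote by $\cE(\om)$ the set of $\om$-psh functions $\chi$ such that $\MA(\chi)=\om_\chi^n/\int\om^n$ is a probability measure, and likewise for other K\"ahler forms on $X$. We recall some standard facts; see \cite{begz,egz,gz,ddl}.
\begin{itemize}
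\item[(P1)] If $\chi\in\cE$ and $\chi'$ is $\om$-psh then $\int_{\{\chi<\chi'\}}\om_{\chi'}^n\le\int_{\{\chi<\chi'\}}\om_\chi^n$. If the right hand side vanishes then $\chi'\le\chi$. If closed positive currents satisfy $\alpha_i^n\ge f_i\sigma$ for a non-pluripolar measure $\sigma$, then $\alpha_1\wedge\dots\wedge\alpha_n\ge(f_1\cdots f_n)^{1/n}\sigma$.
\item[(P2)] Sums and mixed products of currents of full mass have full mass. Within $\cE$, mixed products converge weakly along decreasing or uniformly convergent sequences. This remains true after multiplying by uniformly bounded quasi-continuous functions converging in capacity. Each $\chi\in\cE$ has zero Lelong numbers on $Y$ \cite{bbegz}. So if $\om$-psh functions $\chi_j$ tend to $\chi$ in $L^1$, then $e^{-\chi_j}\to e^{-\chi}$ in every $L^p$, $p<\infty$ \cite{dk}.
\item[(P3)] Every non-pluripolar probability measure is $\MA(\chi)$ for some $\chi\in\cE$. If its density is bounded in $L^p$, $p>1$, then the oscillation of $\chi$ is bounded, and this holds uniformly for the forms $\om+\delta\om_Y$, $0\le\delta\le1$. If $\chi_j\to\chi$ in $L^1$, $\om_{\chi_j}^n\ge f_j\,d\lambda$ and $f_j\to f$ a.e., then $\om_\chi^n\ge f\,d\lambda$.
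\item[(P4)] The Monge-Amp\`ere measure of the $\om$-psh envelope $\Env(f)$ of a quasi-continuous function is carried by $\{\Env(f)=f\}$. If $\chi\in\cE$ and $b\ge1$ then $\Env(b\chi)\in\cE$.
\end{itemize}

If $\chi,\chi'\in\cE$ and $w=\chi'-\chi$ is bounded, the \emph{relative energy} is
\[E(\chi',\chi)=\frac1{(n+1)\int\om^n}\sum_{j=0}^n\int w\,\om_{\chi'}^j\wedge\om_\chi^{n-j}.\]
It is additive, it is continuous along decreasing sequences with uniformly bounded differences, and
\begin{equation}\label{E}
\int w\MA(\chi')\le E(\chi',\chi)\le\int w\MA(\chi).
\end{equation}
For potentials of finite energy it is the difference of the usual energies $E(\chi')-E(\chi)$.

A path $\chi_t$ is a \emph{subgeodesic} if it is $\om$-psh in $(x,\tau)$, where $t=\tau+\bar\tau$. The \emph{geodesic} from $\chi$ to $\chi'$ is the largest subgeodesic with boundary values at most $\chi$ and $\chi'$. It is uniformly Lipschitz in $t$, it solves the homogeneous Monge-Amp\`ere equation, and $E$ is affine along it. All this follows from the bounded case by truncation and (P2).

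By a \emph{pole function} we mean $\rho=\frac1m\log|s|^2\le-1$, with $0\ne s\in H^0(X,L^m)$. It is $\om$-psh, and $dd^c\rho=-\om$ on $\{s\ne0\}$. The next lemma is essentially due to Di Nezza and Lu \cite{dl}.

\begin{lemma}\label{cont}
Let $\chi\in\cE$ satisfy $\MA(\chi)\le ge^{-b\rho}d\lambda$, with $g\in L^p$, $p>1$, $b\geq0$. Then $\chi\ge a\rho-C_a$ for all $a>0$, and $\chi$ is continuous on $\{s\neq0\}$.
\end{lemma}
\begin{proof}
Assume $\chi\le-1$ and $a\le\frac12$. For an $\om$-psh function $\eta\le0$ and $R\ge0$, let $G=\{\chi<(1-2a)\eta+a\rho-R\}$. The density of $1_G\MA(\chi)$ is at most $1_G\,ge^{-b\chi/a}$. For $1<p'<p$, this is small in $L^{p'}$ when $G$ has small volume. In that case (P3) gives $u$ with $\MA(u)\ge2a^{-n}1_G\MA(\chi)$ and $-C\le u\le0$, where $C$ is independent of $a$. By (P1),
\[\chi\ge(1-2a)\eta+a\rho+au-R .\]
Taking $\eta=0$ and $R$ large proves the lower bound. In particular $2\chi\ge\rho-C'$. Now take $R=(C'+1)a$, and let $\eta$ run through continuous $\om$-psh functions decreasing to $\chi$ \cite{cgz}. The sets $G$ decrease to a null set, so eventually $(1-2a)\eta+a\rho-C''a\le\chi\le\eta$. This proves continuity.
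\end{proof}

For the rest of this section $(X,\Delta)$ is log canonical and $\eps>0$ is small.

\begin{lemma}\label{Tlemma}
For $\ph\in\cE(\om)$, equation \eqref{T} has a unique solution $T_\eps\ph\in\cE(\om_\eps)$, and it dominates every subsolution. The map $T_\eps$ is monotone, and commutes with constants and with decreasing limits in $\cE(\om)$. The function $T_\eps0$ has finite energy. Writing $\nu_\eps(\ph)=\MA(T_\eps\ph)$, for bounded $w=\ph'-\ph$ we have
\begin{equation}\label{ET}
\int w\,\nu_\eps(\ph')\le E(T_\eps\ph',T_\eps\ph)\le\int w\,\nu_\eps(\ph).
\end{equation}
\end{lemma}
\begin{proof}
Take a pole function $\rho$ whose section vanishes on $X^{\rm sing}\cup\operatorname{Supp}\Delta$. On $\{\rho\ge-k\}$ the measure $\mu$ has mass $O(k^n)$ and density at most $e^{Ck}$. By Skoda's exponential integrability, the $\mu$-integral of an $\om$-psh function over this set is $O(k^{n+1})$. So $\mu_0=(-\rho)^{-n-3}\mu$ integrates all $\om$-psh functions, and is a multiple of $\MA(\chi_1)$ for some $\chi_1\le0$ of finite energy. The function $-\log(-\rho)$ is also $\om$-psh of finite energy. For $C$ large,
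\[\chi_0=\tfrac16\big(\chi_1-\log(-\rho)+\Env(6\ph)\big)-C\in\cE(\om_\eps)\]
is therefore a subsolution of \eqref{T}, of finite energy if $\ph=0$.

If we restrict $\mu$ to $\{\ph+\rho>-k\}$, the equation has a bounded solution \cite{egz}. By (P1) these solutions decrease with $k$ and stay above $\chi_0$. By (P2) the limit solves \eqref{T}. The remaining formal properties follow from (P1) and (P3).

Finally $\int e^{(T_\eps\ph'-T_\eps\ph-w)/\eps}\nu_\eps(\ph)=1$. Jensen's inequality and \eqref{E} give the upper bound in \eqref{ET}, and the lower bound follows by symmetry.
\end{proof}

Intrinsically, $T_\eps$ sends metrics on $L$ to metrics on $L+\eps K$. So automorphisms of $(X,\Delta,L)$ preserve weak solutions.

\begin{theorem}[\cite{chen,berndtsson,bb}]\label{BB}
Let $\eta_t$, $t\in[0,1]$, be the geodesic between two K\"ahler potentials on a compact K\"ahler manifold, and $\Phi(z,\tau)$ a local potential for it. Then $dd^c\Phi$ has bounded coefficients, and the K-energy of $\eta_t$ is continuous on $[0,1]$. Locally, $\log\det(\Phi_{z_i\bar z_j})$ is the a.e.\ limit of a sequence of functions $l_k$, uniformly bounded above, with $l_k+k\Phi$ psh.
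\end{theorem}

In particular the entropy of the volume form of $\eta_t$ is continuous. Since $x\log x$ is strictly convex, this volume form depends continuously on $t$ in $L^1$.

The following is a weak form, valid on singular pairs, of the positivity of families of K\"ahler-Einstein metrics discovered by Schumacher \cite{schumacher}.

\begin{proposition}\label{convex}
Let $\ph_t$, $t\in[0,1]$, be a geodesic in $\cE(\om)$. Then $T_\eps\ph_t$ lies below the geodesic from $T_\eps\ph_0$ to $T_\eps\ph_1$.
\end{proposition}
\begin{proof}
Put $\sigma_t=e^{-\ph_t/\eps}\mu$. Its density is lower semicontinuous. For $i=0,1$, choose smooth semipositive volume forms on $Y$ increasing a.e.\ to $\sigma_i$, and add $j^{-1}d\lambda$ to the $j$th one to obtain $\sigma_{i,j}$. Let $\om_j=\om_\eps+\delta_j\om_Y$. By the Aubin-Yau theorem we can solve
\[(\om_j+dd^c\eta_{j,i})^n=V_\eps\,e^{\eta_{j,i}/\eps}\sigma_{i,j}.\]
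Integrating shows that the $\eta_{j,i}$ are uniformly bounded above. For fixed $j$ they are bounded independently of $\delta_j$, by (P3). So we can choose $\delta_j\to0$ with $\delta_j\|\eta_{j,i}\|_\infty\to0$. By (P3) any $L^1$ cluster point of $\eta_{j,i}$ is a subsolution, hence at most $T_\eps\ph_i$.

Let $\eta_{j,t}$ be the geodesic from $\eta_{j,0}$ to $\eta_{j,1}$. Along a subsequence, $\limsup_j\eta_{j,t}$ lies below the geodesic from $T_\eps\ph_0$ to $T_\eps\ph_1$. It remains to show that it lies above $T_\eps\ph_t$ a.e. Write $\om_{j,t}=\om_j+dd^c\eta_{j,t}$ and
\[G=\log\frac{\om_{j,t}^n}{V_\eps e^{\eta_{j,t}/\eps}\sigma_t},\qquad I_j(t)=\int_YG_+\,\om_{j,t}^n .\]
The function $I_j$ is continuous on $[0,1]$. At the endpoints $G=\log(\sigma_{i,j}/\sigma_i)$, so $I_j(0)$ and $I_j(1)$ tend to $0$.

Let $D^-=\sum_{b_i<0}|b_i|D_i$, with local psh potential $l$. Let $\Phi$ be a local potential of $\eta_j$. By the definition of $G$, the function $G+l+\Phi/\eps$ is the sum of $\log\det(\Phi_{z_i\bar z_j})$ and a psh function. Replace the former by $l_k$, and call $G_k$ the resulting approximation of $G$. Then $(G_k)_++l+(k+1/\eps)\Phi$ is a maximum of two psh functions. Since $(dd^c\Phi)^{n+1}=0$, letting $k\to\infty$ gives
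\[dd^c(G_++l)\wedge(dd^c\Phi)^n\ge0 .\]
Integrating over the fibres, we find that
\[I_j(t)+\sum_{r=0}^{n-1}\int_{D^-}\eta_{j,t}\,\om_{j,t}^r\wedge\om_j^{n-1-r}\]
is convex. As $D^-$ is exceptional, the sum is $O(\delta_j\|\eta_j\|_\infty)$. Hence $I_j(t)\to0$ for all $t$.

Now fix $c>0$ and apply (P1) on $\Omega_j=\{\eta_{j,t}<T_\eps\ph_t-c\}$. Since $1-e^{-G}\le G_+$,
\[V_\eps\,\nu_\eps(\ph_t)(\Omega_j)\le\int_{\Omega_j}\om_{j,t}^n\le e^{-c/\eps}V_\eps\,\nu_\eps(\ph_t)(\Omega_j)+I_j(t).\]
So $\nu_\eps(\ph_t)(\Omega_j)\to0$. This suffices, because $\nu_\eps(\ph_t)$ has positive density a.e.
\end{proof}

It follows that the additive functional
\[m_\eps(\ph',\ph)=E(T_\eps\ph',T_\eps\ph)-E(\ph',\ph)\]
is convex along geodesics in $\ph'$. For smooth data, $m_\eps/\eps$ tends to the difference of the K-energies.

\section{Proof of Theorem \ref{main}}
We first reduce the theorem to Proposition \ref{rigid}, and then prove that proposition. Fix $A>|\Sb|$ with $A\om\pm\theta\ge2\om$.

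\subsection{CscK metrics are weak solutions}
Let $\om_\ph$ be a cscK metric, with $\ph\le0$ and scalar curvature $S$. Write $\nu=\MA(\ph)=e^F\mu$ and $\Box=\tr_{\om_\ph}dd^c$. Then on $U$
\begin{equation}\label{eq}
\Box F+\tr_{\om_\ph}\theta=-S .
\end{equation}
Shrink $U$ so that $X\setminus U=D$ is the zero set of a section vanishing on $Z$, with pole function $\rho$. Choose a second pole function $\rho'$, whose divisor $D'$ contains $Z$ and has no component in common with $D$. Call a function $g$ on $U$ \emph{slow} if
\[|g|\le-a\rho-C_a\max(\rho,\rho')\qquad\text{for all }a>0 .\]
By assumption $F$ is slow. So is $\ph$, by Lemma \ref{cont}.

Let $\gamma$ be smooth and convex, with $\gamma(x)=0$ for $x\le-2$ and $\gamma(x)=1+x$ for $x\ge-\frac12$. The functions $\eta_k=\gamma(\rho/k)$ have compact support in $U$ and increase to $1$.

\begin{lemma}\label{cutoff}
If $g$ is slow then $\int|g\,\Box\eta_k|\,\nu\to0$.
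\end{lemma}
\begin{proof}
The function $\rho_k=k(\eta_k-1)$ is $\om$-psh, and $\rho\le\rho_k\le0$. Near the support of $\eta_k$, $\ph$ agrees with $\ph_k=\max(\ph,-c_k)$ for some $c_k=o(k)$. With $\rho'_k=\max(\rho',-2k)$, the integral is at most
\[\frac n{kV}\int(2ak-C_a\rho'_k)\,(\om+\om_{\rho_k})\wedge\om_{\ph_k}^{n-1}.\]
The first term is $4na$. In the second integral, replacing $\om_{\ph_k}$ by $\om$ costs $O(c_k)$, by integration by parts. Another integration by parts gives
\[\int(-\rho')(\om+\om_{\rho_k})\wedge\om^{n-1}\le C+C\int_{D'}(-\rho)\,\om^{n-1}<\infty .\]
So the upper limit is at most $4na$, for every $a>0$.
\end{proof}

\begin{proposition}\label{weak}
The pair $(X,\Delta)$ is log canonical, $S=\Sb$, and $\ph$ is a weak solution.
\end{proposition}
\begin{proof}
Integrating \eqref{eq} against $\eta_k\nu$ gives $S=\Sb$, by Lemma \ref{cutoff} and (P2).

Choose $N$ so that $G=\{F+A\ph<-N\}$ has $\nu(G)\le(3A)^{-n}$. Take $\psi\in\cE$ with $\psi\le0$ and $\MA(\psi)\ge(3A)^n1_G\nu$. The function $g=\psi-A\ph-N-F$ is positive only on $G$, and there
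\[\Box g=\tr_{\om_\ph}(A\om+\theta+dd^c\psi)-nA+\Sb\ge2nA+\Sb\ge1 .\]
By Kato's inequality $\Box g_+\ge1_{\{g>0\}}$. Since $g_+$ is slow, Lemma \ref{cutoff} gives $g\le0$. Hence $\int e^\psi\mu<\infty$. By (P2) and H\"older's inequality, the density of $\mu$ lies in $L^r$ for all $r<1$. So all $b_i\le1$.

Now $T_\eps$ is defined. Put $\kappa=1-\eps\Sb/n$, and define $g$ by $(\om_\eps+dd^cT_\eps\ph)^n=e^g\kappa^n\om_\ph^n$. Up to a constant $g=(T_\eps\ph-\ph)/\eps-F$, so $g_+$ is slow. By \eqref{eq} and (P1),
\[\eps\,\Box g=\tr_{\om_\ph}(\om_\eps+dd^cT_\eps\ph)-n\kappa\ge n\kappa(e^{g/n}-1).\]
As before this forces $g\le0$, which is \eqref{W}.
\end{proof}

\subsection{A variational characterisation}
Since $V_\eps/V=1-\eps\Sb+O(\eps^2)$, any weak solution $\ph$ satisfies
\begin{equation}\label{W2}
\nu_\eps(\ph)\le(1+C\eps^2)\MA(\ph).
\end{equation}
Both are probability measures, so they differ by $O(\eps^2)$ in total variation. In particular $\MA(\ph)$ is absolutely continuous, with positive density a.e.

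\begin{proposition}\label{var}
Let $\ph$ be a weak solution and let $\ph_1$ be $\om$-psh, with $\ph_1-\ph$ bounded.
\begin{enumerate}
\item $m_\eps(\ph_1,\ph)\ge-C\eps^2\big(\sup(\ph_1-\ph)-E(\ph_1,\ph)\big)$, with $C$ as in \eqref{W2}.
\item $\ph_1$ is a weak solution if and only if $m_\eps(\ph_1,\ph)\le O(\eps^2)$. In that case the geodesic from $\ph$ to $\ph_1$ consists of weak solutions.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\ph_t$ be the geodesic, $R=\sup(\ph_1-\ph)$ and $w_t=\ph_t-\ph-Rt\le0$. For fixed $\eps$ we have $\nu_\eps(\ph_t)=(1+O(t))\nu_\eps(\ph)$. By convexity, \eqref{E}, \eqref{ET} and \eqref{W2},
\begin{align*}
t\,m_\eps(\ph_1,\ph)&\ge\int w_t\,\big(\nu_\eps(\ph)-\MA(\ph)\big)-O(t^2)\\
&\ge C\eps^2\int w_t\MA(\ph)-O(t^2)\ \ge\ C\eps^2t\big(E(\ph_1,\ph)-R\big)-O(t^2).
\end{align*}
This proves the first part. Exchanging $\ph$ and $\ph_1$ gives the ``only if'' in the second. The last assertion will follow by convexity. So assume $m_\eps(\ph_1,\ph)\le O(\eps^2)$; we must prove \eqref{W} for $\ph_1$.

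\emph{Almost critical points.} Consider the $\om$-psh functions $\ph'\le\ph_1$ with $\ph_1-\ph'$ bounded. They form a complete metric space for the sup norm. On it, the continuous functional
\[\mathcal G(\ph')=m_\eps(\ph',\ph_1)+\eps^{3/2}E(\ph_1,\ph')\]
is at least $\frac12\eps^{3/2}E(\ph_1,\ph')-C\eps^2$, by the first part. Ekeland's principle gives $\ph'$, depending on $\eps$, with $\mathcal G(\ph')\le0$ and
\[\mathcal G(\ph'')\ge\mathcal G(\ph')-\eps^{n+1}\|\ph''-\ph'\|_\infty\qquad\text{for all }\ph''.\]
Take $\ph''=\Env(\ph'-sf)$, with $f$ continuous and $0\le f\le1$. By \eqref{E}, \eqref{ET} and (P4),
\[\mathcal G(\ph'')-\mathcal G(\ph')\le-s\int f\,\nu_\eps(\ph')+(1+\eps^{3/2})\,s\int f\MA(\ph'').\]
Let $s\to0$. It follows that the measure $\sigma=\min\big(\MA(\ph'),(1+\eps^{3/2})^{-1}\nu_\eps(\ph')\big)$ satisfies
\begin{equation}\label{ekeland}
\|\nu_\eps(\ph')-(1+\eps^{3/2})\sigma\|\le\eps^{n+1}.
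\end{equation}

\emph{Convergence to $\ph_1$.} As $\eps\to0$ we have $E(\ph_1,\ph')\to0$. So for each $c>0$, the $\MA(\ph')$-measure of $\{\ph'\le\ph_1-c\}$ tends to $0$. Off this set $\MA(\ph')=\MA(\max(\ph',\ph_1-c))$, hence $\MA(\ph')\to\MA(\ph_1)$ weakly by (P2). Comparing $\ph'$ with $(1-a)\ph_1+a\ph-2c$ by (P1), for $a$ small, shows that the $\MA(\ph)$-measure of $\{\ph'<\ph_1-3c\}$ also tends to $0$. Hence $\ph'\to\ph_1$ in $L^1$.

\emph{The inequality.} Fix a small $\delta>0$ and numbers $a>a'>1-\delta\Sb/n$. Define the measure $\beta$ by $(\om_\delta+dd^cT_\delta\ph')^n=a^nV\beta$, and put $r=\eps/\delta$. For a suitable constant $c$, the set
\[G=\{T_\eps\ph'<(1-r)\ph'+rT_\delta\ph'-\eps c\}\]
is the set where the density of $\nu_\eps(\ph')$ is less than that of $\beta$. In particular $\sigma\le\beta$ on $G$. By (P1) and \eqref{ekeland},
\[(1-r+ra')^n\sigma(G)+r^n(a-a')^n\beta(G)\le\frac{V_\eps}V\Big((1+\eps^{3/2})\sigma(G)+\eps^{n+1}\Big).\]
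For small $\eps$ the coefficient of $\sigma(G)$ is larger on the left, by the choice of $a'$. So $\beta(G)=O(\eps)$. Off $G$ we have $\beta\le\nu_\eps(\ph')$. Therefore every weak limit of $\beta$ is at most $\MA(\ph_1)$.

In particular, a weak limit of $\nu_\delta(\ph')$ is a probability measure which does not charge $D$. On $U$ it is at most $\nu_\delta(\ph_1)$, by (P2) and the inequality $T_\delta\ph'\le T_\delta\ph_1$. So it equals $\nu_\delta(\ph_1)$. Thus $(\om_\delta+dd^cT_\delta\ph_1)^n\le a^n\om_{\ph_1}^n$, and we let $a\to1-\delta\Sb/n$.
\end{proof}

\subsection{Reduction to Proposition \ref{rigid}}
Let $(\cX,\cL)$ be a test configuration and $z$ the coordinate on $\C$. An $S^1$-invariant Fubini-Study metric on $\cL$ gives smooth $\om$-psh functions $\psi_t=O(1+t)$, where $t=-\log|z|^2\ge0$.

\begin{lemma}\label{slope}
$\limsup_{t\to\infty}t^{-1}m_\eps(\psi_t,0)\le\eps\DF(\cX,\cL)+O(\eps^2)$.
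\end{lemma}
\begin{proof}
The function $\chi_t=(1-\eps A)\psi_t$ is $\om_\eps$-psh. Let $\sigma_t$ be its Monge-Amp\`ere measure and $E_\eps$ the energy for $\om_\eps$. Jensen's inequality gives $\int(T_\eps\psi_t-\psi_t)\sigma_t\le\eps\int\log(\sigma_t/\mu)\sigma_t$. Since $E_\eps$ is concave and $T_\eps0$ has finite energy,
\[m_\eps(\psi_t,0)\le\Big[E_\eps(\chi_t)+\eps A\int\psi_t\,\sigma_t-E(\psi_t)\Big]+\eps\int\log\frac{\sigma_t}\mu\,\sigma_t+C_\eps .\]
Expanding in $\eps$, the bracket is
\[\eps\Big(\frac1V\sum_{j=0}^{n-1}\int\psi_t\,\theta\wedge\om_{\psi_t}^j\wedge\om^{n-1-j}+\Sb E(\psi_t)\Big)+O\big(\eps^2(1+t)\big).\]
Let $\cY$ be an equivariant resolution dominating $\cX$ and $Y\times\C$. By \cite{bhj2}, the coefficient of $\eps$ has slope $V^{-1}K\cdot\bar\cL^n+\Sb\bar\cL^{n+1}/((n+1)V)$ at infinity, where $K$ is pulled back from $X$.

Write $K_{\cY/\C}=K+\sum a_GG$. The curvature of $\chi_t$ extends to a smooth semipositive form $\Omega$ on $\cY$, representing $\cL_\eps=(1-\eps A)\cL+\eps(K+AL)$. Comparing $\Omega^n\wedge i\,dz\wedge d\bar z$ with a volume form on $\cY$ gives
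\[\log(\sigma_t/\mu)\le C-\sum a_G\log|s_G|^2 .\]
Use invariant metrics here. By Poincar\'e-Lelong, $dd^c$ of the radial function $\int_{\cY_z}\log|s_G|^2\,\Omega^n$ has an atom $G\cdot\cL_\eps^n$ at $z=0$ if $G$ is vertical, and no atom otherwise. So the entropy term has slope at most $\eps V^{-1}\sum_{G\,{\rm vertical}}a_G\,G\cdot\cL^n+O(\eps^2)$. Finally, $K+\sum_{G\,{\rm vertical}}a_GG$ pushes forward to $K_{\bar\cX/\PP^1}+\bar\Delta$.
\end{proof}

For each smooth $\om$-psh function $\chi$ there is a geodesic ray $\ell^\chi_t$ starting at $\chi$, with $\ell^\chi_t-\psi_t$ uniformly bounded \cite{berman}. Let $\ph\le0$ be our cscK potential and $\ph^k=\max(\ph,-k)$. As $s\to\infty$, the geodesics on $[0,s]$ from $\ph^k$ to $\ell^0_s$ decrease to a ray $\ph^k_t$ with $\ell^0_t-k\le\ph^k_t\le\ell^0_t$. Its Lipschitz constant in $t$ is independent of $k$. As $k\to\infty$ these rays decrease to a ray $\ph_t$ starting at $\ph$. Apply convexity and Lemma \ref{slope} to $\ph^k_t$, and pass to the limit. We obtain
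\begin{equation}\label{ray}
\ph_t\le\ell^0_t,\qquad E(\ph_t,\ph)=E(\ell^0_t,0),\qquad m_\eps(\ph_t,\ph)\le t\big(\eps\DF(\cX,\cL)+O(\eps^2)\big).
\end{equation}
Propositions \ref{weak} and \ref{var} now give $\DF(\cX,\cL)\ge0$.

Suppose that $\DF(\cX,\cL)=0$. Then $\cX_0$ is reduced, since otherwise a normalised base change would have negative invariant \cite{lixu,bhj1}. By \eqref{ray} and Proposition \ref{var} every $\ph_t$ is a weak solution. So $\ph_t=g_t^*\ph$ by Proposition \ref{rigid}.

For a section $\sigma\in H^0(X,L^m)$, the flow of $\Im\xi$ preserves the distribution of $|\sigma|^2e^{-m\ph}$ under $\MA(\ph)$. Its orbits in $H^0(X,L^m)$ are therefore bounded, and it generates a compact torus. So $g_t$ acts on each $H^0(X,L^m)$ diagonalisably, with positive eigenvalues. Choose a smooth $\om$-psh function $\chi$ invariant under the torus. Then $g_t^*\chi$ is a geodesic ray.

We claim that $g_t^*\chi=\ell^\chi_t$. The quantity $E(g_t^*\chi',\chi')$ is the same for all bounded $\chi'$, and by truncation also for $\chi'=\ph$. So the two rays have the same energy, by \eqref{ray}. For $C$ large,
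\[p_s=g_s^*\max(\ph-C,\chi-Cs)\]
lies below both rays at time $s$. Because $\ph$ has full mass, $E(g_s^*\chi,p_s)=o(s)$. The geodesic on $[0,s]$ from $\chi$ to $p_s$ lies below both rays, and at a fixed time $t$ its energy tends to theirs as $s\to\infty$. Thus $\Env(\min(g_t^*\chi,\ell^\chi_t))$ has the same energy as both, and the claim follows from (P1).

The test configuration is $\operatorname{Proj}$ of the Rees algebra of a filtration of the section ring \cite{bhj1}. For divisible $m$, the order of $\sigma\in H^0(X,L^m)$ in this filtration is the largest integer $r$ such that $z^{-r}\sigma$ extends to $\cX$. As $\cX$ is normal and $\cX_0$ is reduced, $\sup_X|\sigma|^2e^{-m\psi_t}$ is then comparable to $e^{-rt}$. By the claim we may replace $\psi_t$ with $g_t^*\chi$, so $r$ is the least weight of $\xi$ occurring in $\sigma$. Hence the weights are integers, $\xi$ generates a $\C^*$-action on $(X,\Delta,L^m)$, and $(\cX,\cL)$ is the corresponding product.

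This proves Theorem \ref{main}, granted Proposition \ref{rigid}.

\subsection{A maximum principle for weak solutions}
In the next lemma $\ph$ is any weak solution, and $\nu=\MA(\ph)=e^F\mu$. For either sign, a \emph{$\pm$test function} is a function $h=\pm(B\ph-\psi)$, where $B>0$ and $\psi$ is quasi-psh, such that
\[\alpha:=B\om\mp\theta+dd^c\psi=B\om_\ph\mp(\theta+dd^ch)\ge0 .\]
The constant $B$ can always be increased. The minimum of two $+$test functions is again one, and so is the maximum of two $-$test functions.

\begin{lemma}\label{max}
Let $\kappa>\max(0,B\pm\Sb/n)$. If $\alpha^n\ge\kappa^n\om_\ph^n$ on $G=\{\pm(F-h)>0\}$, then $G$ is a null set.
\end{lemma}
\begin{proof}
By \eqref{W2}, $F^\eps=(T_\eps\ph-\ph)/\eps$ tends to $F$ in $\nu$-measure. Fix $c>0$ and let $G_\eps=\{\pm(F^\eps-h)>c\}$. Then $\nu(G_\eps\setminus G)\to0$, and it suffices to show that $\nu(G_\eps)\to0$. For the signs $+$ and $-$ respectively,
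\[G_\eps=\{(1+\eps B)\ph<T_\eps\ph+\eps\psi-\eps c\},\qquad G_\eps=\{T_\eps\ph<(1-\eps B)\ph+\eps\psi-\eps c\}.\]
With $\om'=\om_\eps+dd^cT_\eps\ph$, (P1) gives respectively
\[\int_{G_\eps}(\om'+\eps\alpha)^n\le(1+\eps B)^n\int_{G_\eps}\om_\ph^n,\qquad\int_{G_\eps}\big((1-\eps B)\om_\ph+\eps\alpha\big)^n\le\int_{G_\eps}\om'^n .\]
In total variation $\om'^n=(1-\eps\Sb)\om_\ph^n+O(\eps^2)$. Keep the terms of order at most one in $\alpha$, and use the mixed inequality of (P1). In both cases we get $(\kappa-B\mp\Sb/n)\,\nu(G_\eps)\le o(1)$.
\end{proof}

A \emph{$\pm$barrier} is a $\pm$test function $h$, continuous on $U$, with $\pm F\le\pm h$ a.e. From now on $\ph_t$ is as in Proposition \ref{rigid}, $\ph=\ph_0$, and $\nu_t=\MA(\ph_t)=e^{F_t}\mu$. The time interval is compact, and we allow $0$ to be an interior point. The auxiliary equations in the next proof go back to Chen and Cheng \cite{cc}.

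\begin{lemma}\label{barriers}
Each $\ph_t$ is continuous on $U$. It has barriers of both signs which are bounded on compact subsets of $U$, uniformly in $t$.
\end{lemma}
\begin{proof}
The set $G=\{F_t-A\ph_t>N\}$ has $e^{A\ph}\mu$-measure $O(e^{-N})$. The measure $\nu_t$ is within $O(\eps^2)$ of $\nu_\eps(\ph_t)\le e^{C/\eps}\nu_\eps(\ph)$. So given $0<\delta<1$, we can choose $N$ independent of $t$ with $\nu_t(G)\le(\delta/3A)^n$. Take $\psi\in\cE$ with $\sup\psi=0$ and $\MA(\psi)\ge(3A/\delta)^n1_G\nu_t$. Lemma \ref{max} gives $F_t\le A\ph_t-\delta\psi+N$. By the uniform form of Skoda's theorem, $e^{F_t}$ is bounded in every $L^p$, $p<\infty$.

Next let $G'=\{F_t>A\ph_t-\rho+N'\}$. Since $A\ph_t\ge\rho/2-C$, on $G'$ we have $e^{-\rho}\le Ce^{2(F_t-N')}$. Also $\mu\le e^{-b\rho}d\lambda$ for some $b>0$. So for $N'$ large the density of $1_{G'}\nu_t$ is uniformly small in $L^2$. By (P3) there is $u$ with $-C\le u\le0$ and $\MA(u)=(3A)^n1_{G'}\nu_t+c\,d\lambda$, $c\ge0$. Lemma \ref{max} gives
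\[F_t\le A\ph_t-\rho-u+N' .\]
In the other direction, for a fixed $\eps_0$, \eqref{W2} gives
\[F_t\ge(T_{\eps_0}\ph_t-\ph_t)/\eps_0-C .\]
By Lemma \ref{cont}, the functions $\ph_t$, $T_{\eps_0}\ph_t$ and $u$ are continuous on $U$. The first two stay within bounded distance of $\ph$ and $T_{\eps_0}\ph$. So the two right hand sides are the required barriers.
\end{proof}

On $\C^n$ write $q=|z|^2$, and let $\det v$ denote the Monge-Amp\`ere measure of $v$, normalised so that $\det q=1$.

\begin{definition}\label{local}
A \emph{local solution} with constant $S$ on $\Omega\subset\C^n$ is a continuous psh function $v$ with $\det v=e^f$, together with locally bounded functions $f_-\le f_+$. We require that $f_-$ be lower and $f_+$ upper semicontinuous, that $f_-\le f\le f_+$ a.e., and that the following hold for either sign.

Let $\Omega'\Subset\Omega$ be open, $B>0$ and $\kappa>\max(0,1\pm S/nB)$. Let $p$ be psh on $\Omega'$ and continuous on its closure, and put $h=\pm B(v-p)$. If $\pm f_\pm<\pm h$ on $\partial\Omega'$ and $\det p\ge\kappa^n\det v$ on $\{\pm f>\pm h\}$, then $\pm f_\pm\le\pm h$ on $\Omega'$.
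\end{definition}

This notion is invariant under complex affine changes of coordinates and under adding pluriharmonic functions. The rescaling $r^{-2}v(rz)$ replaces $S$ by $r^2S$.

In a chart of $U$, a potential $v_t$ of $\om_{\ph_t}$ is a local solution with constant $\Sb$. To see this, add the local function $\log\mu$ (and a constant) to $F_t$ and to all test functions. Let $f_+$ be the infimum of the $+$barriers and $f_-$ the supremum of the $-$barriers. Take $h$ as in the definition, say for the sign $+$. By compactness there is a barrier $h_0$ with $h_0<h$ on $\partial\Omega'$. The function equal to $\min(h,h_0)$ on $\Omega'$ and to $h_0$ elsewhere is a test function, with some constant $B'\ge B$. Up to a null set, it can be less than $f$ only on the open set $\{h<h_0\}$. There $\alpha=B\,dd^cp+(B'-B)\om_{\ph_t}$. By (P1), Lemma \ref{max} applies with the constant $B\kappa+B'-B$. So this function is a barrier, and $f_+\le h$ on $\Omega'$.

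\subsection{Small perturbations are smooth}
Here $B_r$ is the ball of radius $r$ and $\Box=\sum\partial_i\partial_{\bar i}$. We use the following form of Ko\l odziej's theorem (see \cite{gkz}). On a ball, the solutions of $\det p=g$ with fixed smooth boundary values and $0\le g\le C$ exist and are equicontinuous.

\begin{proposition}\label{reg}
Given $C_0$ there is $e>0$ with the following property. Let $v$ be a local solution on $B_1$ with $|f_\pm|\le C_0$, $|v-q|\le e$ and $|S|\le e$. Then on $B_{1/8}$, $dd^cv\ge\frac12dd^cq$ is a smooth metric of scalar curvature $S$, and each derivative of $v$ obeys a universal bound.
\end{proposition}
\begin{proof}
\emph{Step 1. If $|f_{j,\pm}|\le C_0$, $S_j\to0$ and $v_j\to q$ uniformly, then $f_{j,\pm}\to0$ locally uniformly.}

Fix $b>0$ and a ball $\Omega'\Subset B_1$ with centre $x$. Choose $\delta>0$ with $(1-\delta)^n>e^{-b}$. Apply Definition \ref{local} to $h=B(q-\delta|z-x|^2-v_j)-b$, with $B$ so large that $h<-C_0$ on $\partial\Omega'$ for large $j$. This gives $f_{j,-}\ge-b-B\delta|z-x|^2-o(1)$. Hence $f_{j,-}\ge-o(1)$ locally uniformly. Since $e^{f_j}\to1$ weakly, $f_j\to0$ locally in measure.

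Now solve $\det p_j=2^ne^{C_0}1_{\{f_j>b\}}$ on $\Omega'$, with the boundary values of the pluriharmonic function $q-|z-x|^2$. Then $p_j$ tends uniformly to this function. The definition applies to $h=B(v_j-p_j)+2b$ for $B$ large. It gives $f_{j,+}\le2b+B|z-x|^2+o(1)$, as required.

\emph{Step 2. Suppose $|v_j-q|,|f_{j,\pm}|\le e_j\to0$ and $S_j=o(e_j)$. Then, along a subsequence, $f_{j,\pm}/e_j\to g$ and $w_j=(v_j-q)/e_j\to w$ locally uniformly, where $\Box g=0$ and $\Box w=g$.}

We treat the two limits in turn by one argument. Let $(y_j,y_{j,\pm},\gamma_j)$ be $(f_j/e_j,f_{j,\pm}/e_j,0)$ in the first case and $(w_j,w_j,f_j/e_j)$ in the second. Thus we may assume that $\gamma_j$ converges locally uniformly to a smooth function $\gamma$. Both cases have the following property.
\begin{itemize}
\item[$(*)$] Let $\Omega'\Subset B_1$ be a ball, $\Lambda\ge1$ and $c>0$. Let $p_j$ be psh on $\Omega'$ and continuous on its closure, and put $H_j=\Lambda(q-p_j)$. Suppose that $\pm y_{j,\pm}\le H_j$ on $\partial\Omega'$, and that $\det p_j\ge\big(1+\frac{c\mp\gamma_j}{n\Lambda}\big)^n$ on $\{\pm y_j>H_j\}$. Then $\pm y_{j,\pm}\le H_j+o(1)$ on $\Omega'$.
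\end{itemize}
In the first case this is Definition \ref{local} for $h=\pm\Lambda e_j(v_j-p_j+2e_j)$. In the second it is the comparison principle, together with the concavity of $\det^{1/n}$. For the sign $+$ we compare $v_j+\Lambda e_jp_j$ with $(1+\Lambda e_j)q$, and for the sign $-$ we compare $(1-\Lambda e_j)q+\Lambda e_jp_j$ with $v_j$.

Put $\pm y_\pm(x)=\limsup_{j\to\infty,\,z\to x}\pm y_{j,\pm}(z)$. Pass to a subsequence along which the subgraphs of $\pm y_{j,\pm}$ converge as closed sets, so that further subsequences do not change $y_\pm$. If $b$ is smooth with $\Box b<\pm\gamma$ on $\overline{\Omega'}$, then $p_j=q-b/\Lambda$ satisfies the determinant condition in $(*)$ for large $\Lambda$. Hence, up to a smooth solution of $\Box b=\gamma$, the function $y_+$ is subharmonic and $y_-$ is superharmonic. It remains to show that they agree.

Suppose that $y_+-y_-=3d>0$ at some point, which we translate to the origin, and fix a small $r$. The roles of the two signs are symmetric. So we may assume that, along a subsequence,
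\[G_j=B_r\cap\{y_j>y_+(0)-3d/2\}\]
has at most half the volume of $B_r$. Solve $\det p^0_j=1_{G_j}$ on $B_r$ with boundary values $q$. Then $q\le p^0_j\le r^2$. After rescaling to $B_1$, such solutions lie in a fixed compact set of continuous functions, and this set does not contain $q$ because of the mass bound. So the mean of $p_j^0-q$ is at least $2c_0r^2$, where $c_0>0$ depends only on $n$. We may assume that $p_j^0$ converges uniformly.

Let $M>\max_{\overline B_r}y_+$ and $\Lambda=d/r^2$, and put
\[p_j=p_j^0+c_0(p^0_j-r^2)-M/\Lambda .\]
Then $H_j=M$ on $\partial B_r$ and $H_j\ge M-d$. So $\{y_j>H_j\}\subset G_j$, and there $\det p_j=(1+c_0)^n$. For small $r$, $(*)$ shows that the mean of $y_+$ over $B_r$ is at most $M-c_0d$. As $r\to0$ we can let $M\to y_+(0)$, and this contradicts the mean value inequality.

\emph{Step 3. Iteration.} The limits $g$ and $w$ satisfy universal interior estimates. So by Step 2 there are $r<\frac14$, $e_0$ and $C$ such that the following holds. If $|v-q|,|f_\pm|\le e\le e_0$ on $B_1$ and $|S|\le e^2$, then there is a real quadratic polynomial $Q$, within $Ce$ of $q$, with
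\[|v-Q|\le r^2e/2,\qquad|f_\pm-\log\det Q|\le e/2\qquad\text{on }B_{2r}.\]
Subtract the pluriharmonic part of $Q$, transform the rest into $q$ by a linear map $1+O(e)$, and rescale by $r$. The hypotheses are restored with $e/2$ in place of $e$.

By Step 1 this iteration can be started at every point of $B_{1/4}$. Hence $v$ is close to $q$ in $C^{2,\alpha}(B_{1/4})$ for some $\alpha>0$, and $f_-=f_+$ there.

Let $h$ be $C^2$ on a closed ball, with $\pm(v^{i\bar j}h_{i\bar j}+S)<0$. Definition \ref{local} applies to $p=v\mp h/B$ for large $B$, so $f$ obeys the comparison principle with $h$. Therefore, on small balls, $f$ agrees with the classical solution of $v^{i\bar j}h_{i\bar j}=-S$ with the same boundary values. Schauder estimates for this equation and for $\det v=e^f$ finish the proof.
\end{proof}

\subsection{Proof of Proposition \ref{rigid}}
\emph{Smoothness.} Near a point of $U$ choose coordinates and a potential with $v_0=q+O(|z|^3)$, and rescale a small ball to $B_1$. Lemma \ref{barriers} provides a bound $C_0$ independent of the scale and of $t$. Since $|v_t-v_0|\le C|t|$, Proposition \ref{reg} applies to $v_t$ for small $t$.

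Subtracting the cscK equations for $v_t$ and $v_s$ gives a linear elliptic equation of order four, with uniformly smooth coefficients, for the bounded function $(v_t-v_s)/(t-s)$. So $t\mapsto v_t$ is Lipschitz into every $C^k_{\rm loc}$. The homogeneous Monge-Amp\`ere equation is linear in $\ddot v$, and now reads
\begin{equation}\label{geod}
\ddot v=\xi_t(\dot v),\qquad\xi_t=v^{i\bar j}\dot v_{\bar j}\,\partial_i .
\end{equation}
By induction $\ph_t(x)$ is smooth, and K\"ahler on the fibres, in a neighbourhood $W$ of $U\times\{0\}$.

\emph{The field $\xi_t$ is holomorphic.} We first show that $F_t^\eps=(T_\eps\ph_t-\ph_t)/\eps$ tends to $F_t$ locally uniformly on $W$. The upper bound is \eqref{W2}. For fixed $\eps_0$, large $c$ and $\eps<\eps_0$, the function $\ph_t+\eps(F_t^{\eps_0}-c)$ is a subsolution of \eqref{T}, by (P1) and \eqref{W2}. So $F^\eps_t\ge F^{\eps_0}_t-c$ is locally bounded below, uniformly in $\eps$ and $t$. On a small ball centred at $x$, the function
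\[\ph_t+\eps(F_t-\delta-C|z-x|^2)\]
is a subsolution for small $\eps$, and for large $C$ it lies below $T_\eps\ph_t$ on the boundary. The comparison principle gives $F_t^\eps(x)\ge F_t(x)-\delta$.

Write $\Phi=v_t$ and $\Psi=\log\det v_t$. On $W$ the kernel of $dd^c\Phi$ is spanned by $\partial_\tau-\xi_t$. Differentiating \eqref{geod} twice gives the classical fact that the complex Hessian of $\Psi$ on this vector is $|\bar\partial\xi_t|^2$ (see \cite{schumacher,bb}). Suppose it is positive at a point $(x,t_0)$, with $t_0$ in the interior of the time interval $[t_-,t_+]$. Choose a small neighbourhood $W'$ of this point, and a function $\zeta$ of small $C^2$ norm with $\zeta(x,t_0)>0$ and $\zeta<0$ on $\partial W'$. Then $\Phi+\eps(\Psi+\zeta)$ is psh on $W'$ for small $\eps$. In other words $\ph_t+\eps(F_t+\zeta)$ is $\om_\eps$-psh there.

Let $\eta_t$ be the geodesic joining $T_\eps\ph_{t_-}$ to $T_\eps\ph_{t_+}$. By Proposition \ref{convex}, on $W'$
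\[\eta_t\ge T_\eps\ph_t=\ph_t+\eps F_t+o(\eps).\]
So replacing $\eta_t$ on $W'$ with $\max(\eta_t,\ph_t+\eps(F_t+\zeta))$ yields a subgeodesic. By maximality $\eta_t\ge\ph_t+\eps(F_t+\zeta)$ on $W'$. Hence
\[E(\eta_{t_0},T_\eps\ph_{t_0})\ge\frac1{n+1}\int(\eta_{t_0}-T_\eps\ph_{t_0})\,\nu_\eps(\ph_{t_0})\ge c\eps\]
for some $c>0$. But $E$ is affine along $\eta_t$ and $\ph_t$. So the left hand side is a convex combination of the two numbers $m_\eps(\ph_{t_\pm},\ph_{t_0})$, which are $O(\eps^2)$ by Proposition \ref{var}. This is a contradiction, so $\bar\partial\xi_t=0$ on $W$.

\emph{The field extends.} Let $u=\dot\ph_0$, a bounded smooth function on $U$, and $\xi=\xi_0$. If $v$ is the weight of $\ph$ in a trivialisation of $L$, then $\vartheta=u-\xi(v)$ is holomorphic. These functions define a lift of $\xi$ to $L|_U$. The imaginary part of the lift preserves $\ph$, because $u$ is real.

Let $\Gamma$ be a component of $D$, with coefficient $b\in[0,1]$ in $\Delta$. By normality it suffices to show that $\xi$ and $\vartheta$ extend across a general point of $\Gamma$, and that $\xi$ is tangent to $\Gamma$ if $b>0$.

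Near such a point write $\Gamma=\{z_1=0\}$, and use the coordinates $\zeta=(\log z_1,z_2,\dots,z_n)$. Consider a $\zeta$-ball of fixed radius on which $|z_1|\approx r$. There $|v|\le C|\log r|$, and the density of $\om_\ph^n$ is at least $c_\delta r^{2-2b+\delta}$ for every $\delta>0$. Up to a constant factor,
\[\xi^i\,\om_\ph^n=d\zeta_i\wedge\bar\partial u\wedge\om_\ph^{n-1}.\]
Multiply by $\bar\xi^i$ and a cutoff function, and integrate by parts. Let $M(s)$ be the supremum of $|\xi|$ on the concentric ball of radius $s$. The mean value, Cauchy and Chern-Levine-Nirenberg inequalities give, for $s<s'$,
\[M(s)^2\le C(s'-s)^{-2n-1}\,r^{-(2-2b+\delta)}|\log r|^{n-1}M(s').\]
Iterating, $|\xi|=O(r^{-(2-2b)-2\delta})$ in the coordinates $\zeta$. So $\xi$ is meromorphic, hence a rational vector field on $X$. If $b=1$ it is holomorphic along $\Gamma$ and tangent to it.

Let $b<1$. Write $\xi=z_1^{-k}\xi'$ with $\xi'$ holomorphic and $k\ge0$ minimal.

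Suppose first that $\xi'$ is not tangent to $\Gamma$. At a general point we can choose coordinates so that $\xi=\partial/\partial w$, where $w=z_1^{k+1}$. In the coordinates $(w,z_2,\dots,z_n)$ the density of $\om_\ph^n$ is at least $c_\delta|z_1|^{-2k-2b+\delta}$. It is constant along the ray $w\in i\R_{>0}$, since $\Im\xi$ preserves $\om_\ph$. Hence $k=b=0$.

Suppose next that $\xi'$ is tangent to $\Gamma$ and $k\ge1$. Choose a section $s''$, with pole function $\rho''$, which does not vanish identically on $\Gamma$. We ask that it vanish on $Z$, on the other components of $D$, on the singular loci of $X$ and $\Gamma$, on the images of the exceptional divisors, and on the zeros of $\xi'$ in $\Gamma$. Since $b<1$, Lemma \ref{cont} applies with $\rho''$. So $\ph$ is continuous on $\{s''\ne0\}$, and $\ph-\rho''/2$ attains a minimum on $\Gamma\cap\{s''\neq0\}$.

At a minimum point choose coordinates with $\xi=z_1^{-k}\partial_2$. Then $v_{2\bar2}=z_1^ku_{\bar2}$. Let $z_1\to0$. As $u$ is bounded and $v$ is continuous, $v|_\Gamma$ is harmonic in $z_2$. Thus $dd^c(\ph-\rho''/2)=-\om/2$ along the $z_2$-axis. This is impossible at a minimum.

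So $\xi$ extends as required. The function $\vartheta=u-\xi(v)$ is locally $L^2$ across $\Gamma$. For $b<1$ this holds because $v$ is a bounded psh function. For $b=1$ it holds because $\xi(v)$ has $L^2$ norm $O(|\log r|)$ on the $\zeta$-balls. Hence $\vartheta$ extends too.

\emph{The geodesic follows the flow.} Let $g_t$ be the flow of $\Re\xi$. The derivative of $g_t^*\ph$ is $u\circ g_t$, so $g_t^*\ph-\ph$ is bounded. Differentiating \eqref{geod} and using $\bar\partial\xi_t=0$, we see that $\xi_t$ and $\dot v-\xi_t(v)$ are locally independent of $t$. So near $U\times\{0\}$ the weights of $\ph_t$ and of $g_t^*\ph$ solve the same transport equation $\dot v=\Re(\xi(v)+\vartheta)$. Therefore the weak solution
\[\ph'=g_{-t}^*\ph_t\]
equals $\ph$ on any given compact subset of $U$, once $t$ is small. Both $E(\ph_t,\ph)$ and $E(g_t^*\ph,\ph)$ are linear in $t$, with slope $\int u\MA(\ph)$ by \eqref{E}. Thus $E(\ph',\ph)=0$.

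Consider the bounded real functions on $U$, of mean zero for $\MA(\ph)$, which have the form $\xi'(v)+\vartheta'$ for a holomorphic vector field $(\xi',\vartheta')$ on $(X,L)$. They form a finite dimensional space. So there is a compact set $U'\subset U$ on which each nonzero element takes a positive value. Take $t$ so small that $\ph'=\ph$ on $U'$.

By Proposition \ref{var}, everything above applies to the geodesic from $\ph$ to $\ph'$. Its initial velocity $u'$ therefore lies in this space, and $u'\le\ph'-\ph$ by convexity. Hence $u'=0$ and $\ph'\ge\ph$. Since $E(\ph',\ph)=0$, we get $\ph'=\ph$.

Thus $\ph_t=g_t^*\ph$ for small $t$. If this holds on $[0,t_1]$, then $\om_{\ph_{t_1}}$ is a cscK metric and we can repeat the argument at $t_1$. We obtain the same vector field, because the geodesic is smooth across $t=t_1$ on a Zariski open set. This proves Proposition \ref{rigid}, and with it Theorem \ref{main}.\qed

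\begin{remark}
Propositions \ref{rigid} and \ref{var} also show that two cscK metrics whose potentials differ by a bounded function are related by an automorphism of $(X,\Delta,L)$.
\end{remark}

\subsection{Examples}
The following two examples prove Theorem \ref{sharp}. Uniform K-polystability \cite{hisamoto} asks that $\DF$ dominate a fixed positive multiple of the reduced $L^1$ norm. This norm is the mean absolute deviation of the normalised weights, minimised over twists by a maximal torus of automorphisms.

\begin{example}[A degenerate cusp]
We use the Calabi ansatz, as in \cite{acgt}. Let $C_0,C_1,C_2$ be curves of genus $1,33,57$, with line bundles $N_i$ of degree $3$. The constant curvature metrics $\om_i\in c_1(N_i)$ have scalar curvatures $0,-\frac{64}3,-\frac{112}3$. On the product of the curves put $N=N_0+N_1-N_2$.

Let $Y$ be the $\PP^1$-bundle compactifying the total space of $N^{-1}$, with zero section $Y_0$ and section at infinity $Y_\infty$. Contract $Y_0$ onto $C_1\times C_2$. The result $X$ is a bundle of cones over a plane cubic. It is log canonical, with $\pi^*K_X=K_Y+Y_0$, and it is polarised by $L=N_1+2N_2+Y_\infty$. Neither $N$ nor $N^{-1}$ has sections, and only finitely many translations of $C_0$ preserve $N_0$. So $\Aut^0(X)=\C^*$.

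Let $x$ be the logarithm of the squared fibre norm, so that $dd^cx=\om_0+\om_1-\om_2$. Consider $\om_1+2\om_2+dd^c\Phi(x)$, with momentum coordinate $y=\Phi'(x)\in(0,1)$. Put $p=y(1+y)(2-y)$ and $\Theta(y)=p\,\Phi''$. The scalar curvature is
\[-\frac{64}{3(1+y)}-\frac{112}{3(2-y)}-\frac{\Theta''}p .\]
For $\Theta=2y^4(1-y)$ it equals $-40$. Since $\Theta(1)=0$ and $\Theta'(1)=-p(1)$, the metric is smooth along $Y_\infty$. Towards $Y_0$ we have
\[x\sim-\frac1{2y^2},\qquad\Phi\sim-\frac1y,\qquad\log(\om_\ph^4/\mu)=4\log y+O(1).\]
As $y$ fills $(0,1)$, the volume is $L^4$. So this is a cscK metric on $(X,0,L)$. It has finite energy, because $\int_0^1|\Phi|\,p\,dy<\infty$.

The space $H^0(X,L^k)$ is the sum of weight spaces indexed by $0\le j\le k$. For large $k$ and $j\ge1$ they have dimension
\[3j\,\big(3(k+j)-32\big)\big(3(2k-j)-56\big),\]
and for $j=0$ the dimension is $O(k^2)$. For rational $0<c<1$ let $f=\max(c-y,0)$. Giving the $j$th summand the weight $-kf(j/k)$ defines a test configuration, the deformation to the normal cone of the singular locus. Its invariant is $-2$ times the coefficient of $k^{-1}$ in the mean weight divided by $k$ \cite{don_toric,bhj1}. The Euler-Maclaurin formula gives
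\[\DF\cdot\int_0^1p\,dy=\int_0^1f\,\Theta''\,dy=\Theta(c)=2c^4(1-c).\]
Twisting adds an affine function $l$ to $f$. For small $c$, $\inf_l\int_0^1|f-l|\,p\,dy$ is comparable to $c^3$. So the ratio of $\DF$ to the reduced norm tends to $0$.

The same ansatz without $C_0$ works for curves of genus $7$ and $13$, bundles of degree $1$, and $\Theta=2y^3(1-y)$. It gives a complete cscK metric of infinite energy on the smooth pair $(Y,Y_0)$. So such metrics do occur in Theorem \ref{main}.
\end{example}

\begin{example}[A normal crossing surface]
Let $C$ be an irreducible curve with two nodes, whose normalisation $\widetilde C$ has genus at least $2$. For $z\in\C$, glue the trivial rank two bundle on $\widetilde C$ over the nodes by the matrices
\[\begin{pmatrix}2&0\\0&1/2\end{pmatrix},\qquad\begin{pmatrix}1&z\\0&1\end{pmatrix}.\]
Let $\cX_z$ be the projectivisation. Polarise it by $\mathcal O(1)\otimes H$, with $H$ ample on $C$, and put $X=\cX_1$. For $z=1$ the two matrices have trivial centraliser in $\mathrm{PGL}(2)$, so $\Aut(X)$ is finite.

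The normalisation of $X$ is $\widetilde C\times\PP^1$, and the conductor consists of four fibres. The product of a complete hyperbolic metric and a round metric is a cscK metric on this pair.

Conjugation by diagonal matrices makes the family $\cX_z$ a test configuration, with normal crossing total space. It is not a product, since $\Aut(\cX_0)\supset\C^*$. For large $k$, $H^0(\cX_0,\cL_0^k)$ is a sum of $k+1$ weight spaces of equal dimension, with consecutive weights. The mean weight is thus proportional to $k$, and the Donaldson-Futaki invariant of \cite{don_toric} vanishes. So $X$ is not K-stable.
\end{example}

\end{document}
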